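\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\G{\Gamma}
\def\cP{\mathcal P}
\def\cG{\mathcal G}
\def\cZ{\mathcal Z}
\def\cX{\mathcal X}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\End{\mathrm{End}}
\def\Stab{\mathrm{Stab}}

\begin{document}

\title[Mapping tori are linear over the integers]
{Mapping tori of free group automorphisms are linear over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every automorphism $\phi$ of a finitely generated free group $F$, the
group $F\rtimes_\phi\Z$ embeds in $\SL(n,\Z)$ for some $n$.
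\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the proof of one theorem.

\begin{thmA}\label{Main}
Let $\phi$ be any automorphism of a finitely generated free group $F$. Then
$F\rtimes_\phi\Z$ is isomorphic to a subgroup of $\SL(n,\Z)$ for some $n$.
\end{thmA}

Much of the work on free-by-cyclic groups asks how far they resemble the
fundamental groups of fibred $3$-manifolds with boundary. The quadratic
isoperimetric inequality of Bridson and Groves \cite{BG} is one property
that they all share with those groups. Whether linearity is another has been
a long-standing question, over any field. The answer is known to be positive
when the mapping torus is hyperbolic, since it is then virtually special
\cite{HaW,Agol}. That route is closed in general. Gersten's example
\cite{Gersten} is not a subgroup of any CAT$(0)$ group, and although Button
showed that it is linear, its faithful representations all contain
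unipotents \cite{Bu1,Bu2}. Linearity fails if one allows $\phi$ to be an
injective endomorphism \cite{DS}, or replaces $\Z$ by a free group \cite{FP}.

Linton \cite{Linton} proved that a finitely generated free-by-cyclic group
whose kernel has infinite rank embeds in one whose kernel has finite rank.
Thus we obtain:

\begin{corA}
Every finitely generated, virtually free-by-cyclic group embeds in some
$\SL(n,\Z)$. In particular it is a discrete subgroup of a Lie group.
\end{corA}

Bridson and Groves drew from their theorem a non-deterministic quadratic time
algorithm for the word problem. One can now multiply integer matrices instead,
using \cite{LZ}, or repeated halving of the word together with \cite{HH}.

\begin{corA}
The word problem in $F\rtimes_\phi\Z$ can be solved in logarithmic space. It
can also be solved in deterministic time $O(n\log^2n)$.
\end{corA}

The closest earlier work is that of Wise on tubular groups and graph manifolds
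\cite{Wi2,Wi3}, of Wu and Ye on $3$-manifold groups \cite{WY}, and of Douba and
Tsouvalas on amalgams \cite{DT}. The underlying method goes back to Shalen
\cite{Shalen}. One bends a representation along the edges of a splitting, using
a transcendental parameter, and the result is faithful if certain matrix entries
do not vanish. We keep the non-vanishing condition but dispense with the
parameter: we square the entries and bend by integral reflections. Faithfulness
then comes from positivity, as it does in Tits's representation of a Coxeter
group (Section \ref{s:kernels}).

A mapping torus is assembled in stages, and the main difficulty is that a
representation of one stage need not extend to the next. In the polynomially
growing part, the next stage conjugates certain hyperbolic isometries of a tree
to elements that we have already made unipotent. They must therefore be
unipotent too, and ordinary bending destroys this. In Section \ref{s:trees} we
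bend so that the reflections along their axes generate \emph{affine} Coxeter
groups. In the exponentially growing part we have no convenient splitting. There
we extend representations from a peripheral subgroup by writing the monodromy
as a product of commutators, and carrying each letter away along its own wall in
a finite cover of a Dehn filling (Sections \ref{s:closing} and
\ref{s:extend}). This rests on the theory of special cube complexes
\cite{HW1,Agol,Wi1}, on its relative version due to Einstein and Groves
\cite{EG1,EG2}, and on the cubulation of hyperbolic hyperbolic-by-cyclic groups by
Dahmani, Krishna and Mutanguha \cite{DKM}. We obtain no useful bound on $n$.

The reader may wish to begin with Section \ref{s:kernels}, the statements of
Theorems \ref{Extension} and \ref{TreeThm} and of Proposition \ref{Absorb}, and
then Section \ref{s:end}, where the pieces are put together. Sections
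\ref{s:linear} and \ref{s:absorb} verify the hypotheses of Theorem
\ref{TreeThm} for the two kinds of splitting that arise.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Kernels and Reflections}\label{s:kernels}

A \emph{mapping torus} is a group $G=F\rtimes_\phi\Z$ with $F$ free of finite
rank. We write $\pi:G\to\Z$ for the projection, and call $s\in G$ a
\emph{section} if $\pi(s)=1$. If a section $s$ normalises a finitely generated
subgroup $A\le F$, then $A\rtimes\langle s\rangle$ is a \emph{suspension} of $A$.

\begin{remark}\label{separable}
If $H$ has finite index in a suspension, then $H$ is separable in $G$. Indeed,
by M.~Hall's theorem $H$ is the intersection of the subgroups $NH$, where $N$ is
characteristic of finite index in $F$. In particular $G$ is residually finite
and induces the full profinite topology on each suspension.
\end{remark}

\subsection{Lattices and kernels}

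A \emph{lattice} for a group $G$ is a finitely generated free abelian group on
which some subgroup of finite index in $G$ acts. It is \emph{genuine} if all of
$G$ acts. \emph{When we say that lattices are isomorphic, trivial or unipotent,
or that a map to a lattice is equivariant, we mean that this holds for some
subgroup of finite index.} By induction of representations, a suitable finite
sum of conjugates of any lattice is isomorphic to a genuine one. A \emph{class}
of lattices is a collection that contains the trivial lattices and is closed
under sums, tensor products, duals and conjugation by $G$.

Let $X$ be a $G$-set with finitely many orbits. A \emph{kernel} on $X$, from the
lattice $V$, is a function $k(x,x')=\langle u^*_x,u_{x'}\rangle$, where
$u:X\to V$ and $u^*:X\to V^*$ are equivariant. The kernels from a class form a
ring that is closed under transposition. The orbits of a subgroup of finite
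index will be called \emph{colours}. Any integer function of the colours of $x$
and $x'$ is a kernel from a trivial lattice.

A kernel is \emph{definite} if its zero set is the diagonal, and \emph{proper} if
each level set lies in finitely many $G$-orbits. It \emph{isolates} a pair $p$ in
a set $Y\subset X\times X$ if it vanishes at $p$ and its zeros in $Y$ lie in
finitely many $G$-orbits. We say that $X$ is \emph{resolved} by a class if every
$G$-orbit in $X\times X$ is the zero set of a kernel from that class.

\begin{lemma}\label{Isolate}
Suppose that $X$ has finitely generated abelian stabilisers and carries a
definite kernel. Let $G'\le G$ have finite index.
\begin{enumerate}
\item If the pairs $p,q$ lie in different $G'$-orbits, then there is a colouring
in which no $G'$-translate of $p$ has the same colours as $q$.
\item If $k$ isolates $p$ in $Y$, then by adding a function of colours to $k^2$
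one obtains a kernel that vanishes at $p$ and whose zeros in $Y$ lie in $G'p$.
\item If $Y$ is $G$-invariant and each of its pairs can be isolated in $Y$, then
every finite union of orbits in $Y$ is the zero set in $Y$ of a kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $u:X\to V$ of a definite kernel is injective. In proving (1) we may
shrink $G'$ so that $u$ is $G'$-equivariant, and assume that $p=(x,y)$ and
$q=(x,y')$. Then $u_{y'}\notin G'_xu_y$. The polycyclic group $V\rtimes G'_x$ is
conjugacy separable \cite{Formanek}, so this remains true modulo some integer
$m$. Colour by a normal subgroup of finite index in $G'$ that acts trivially on
$V/mV$. Part (2) follows from (1). For (3), multiply finitely many conjugates of
the kernels given by (2).
\end{proof}

\subsection{Bending by reflections}\label{ss:bend}

Let $G$ act cocompactly on a CAT$(0)$ cube complex $X$, and let $k$ be a kernel
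from $V$ on the set of hyperplanes, vanishing on equal pairs and on crossing
pairs. Write $[h]$ for the colour of $h$, and suppose that crossing hyperplanes
have different colours. Fix an integer $N$ and a symmetric integer function $b$
on pairs of colours, equal to $-2$ on the diagonal and to $0$ on the colours of
crossing hyperplanes. In the lattice
$V'=(V\otimes V)\oplus\Z^{\rm colours}\oplus\Z\omega$, with its action $\rho$, put
\[
\alpha_h=u_h\otimes u_h+[h],\qquad
\beta_h=N\,u_h^*\otimes u^*_h+b([h],\cdot)+\omega^* .
\]
Then $\beta_h(\alpha_{h'})=Nk(h,h')^2+b([h],[h'])$. The maps
$s_h(x)=x+\beta_h(x)\alpha_h$ are involutions, and they commute when the
hyperplanes cross. So the product $s(v,v')$ of the $s_h$ along an edge-path from
$v$ to $v'$ depends only on $v$ and $v'$.

Fix a vertex $o$. The formula $\rho'(g)=s(o,go)\rho(g)$ defines a new action, the
\emph{bent} lattice. On the stabiliser of a vertex $v$ it is conjugate to $\rho$,
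by $s(o,v)$. Let $\lambda$ be the sum of the colour coordinates. The vectors
$\omega_v=s(o,v)\omega$ and covectors $\lambda_v=\lambda\circ s(v,o)$ are
$\rho'$-equivariant, so $\Sigma(v,v')=\lambda_{v'}(\omega_v)$ is a kernel on
$X^{(0)}$. If a geodesic from $v$ to $v'$ crosses $h_1,\dots,h_n$, then
\begin{equation}\label{recursion}
\Sigma(v,v')=\sum_{j=1}^nc_j,\qquad\text{where}\quad
c_j=1+\sum_{i<j}\beta_{h_j}(\alpha_{h_i})\,c_i .
\end{equation}

\begin{lemma}[Reflection Lemma]\label{Reflect}
Suppose that $k$ vanishes on no osculating pair. Take $N=6$, and $b=0$ off the
diagonal. Then $c_j\ge1+2\sum_{i<j}k(h_j,h_i)^2c_i$. In particular $\Sigma$ is
definite, $\Sigma(v,v')\ge n$, and $\Sigma(v,v')\ge k(h_j,h_i)^2$ for all $i<j$.
\end{lemma}

\begin{proof}
We show by induction that in addition $c_j\ge2c_i$ whenever $i<j$ and $h_i$ is
disjoint from $h_j$. Let $c$ be the largest such $c_i$, or $0$ if there is none.
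By induction it is attained at a hyperplane that is not separated from $h_j$ by
any other, and which therefore osculates with $h_j$. So
$\sum_ik(h_j,h_i)^2c_i\ge c$. Hyperplanes of one colour are disjoint, so the
$c_i$ with $[h_i]=[h_j]$ at least double at each step, and their sum is at most
$2c$. Hence $c_j\ge1+6\sum_ik(h_j,h_i)^2c_i-4c$, which gives both inequalities.
\end{proof}

\section{Closing Up Walls}\label{s:closing}

\subsection{The Closing Lemma}

Let a hyperbolic group $\G$ act freely and cocompactly on a CAT$(0)$ cube complex
$X$, and put $X^*=X\cup\partial X$.

\begin{lemma}[Closing Lemma]\label{Closing}
Let $J_0,\dots,J_m\subset X^*$ be closed, and let $B\subset X$ be compact and
non-empty. There are convex subcomplexes $Y,N_i,C_i$ containing $B$, with $Y$
compact, a subgroup $\G'$ of finite index, and a $\G'$-invariant cubical
retraction $r:X\to Y$, such that:
\begin{enumerate}
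\item $N_i$ contains every cube that meets $J_i$, and $C_i$ is the component of
$r^{-1}(N_i\cap Y)$ that contains $N_i\cap Y$;
\item if $J_i\cap J_j\cap\partial X=\emptyset$, then
$C_i\cap C_j=C_i\cap N_j=N_i\cap N_j\subset Y$;
\item $Y$ and the $C_i/\Stab_{\G'}(C_i)$ embed in $X/\G'$, and the images of any
two of $Y,C_0,\dots,C_m$ meet in the image of their intersection.
\end{enumerate}
Moreover $r(h)\subset h$ for each hyperplane $h$ that meets $Y$.
\end{lemma}

\begin{proof}
Let $N_i$ be the convex hull of the cubes that meet $J_i\cup B$. It lies within
bounded distance of the union of the geodesics joining these cubes \cite{SW}, so
its limit set is contained in $J_i$. Thus $N_i\cap N_j$ is compact for each pair
as in (2). Choose $Y$ to contain $B$ and every cube that meets one of these
intersections.

By \cite{Agol} we may assume that $X/\G$ is special, with no self-osculation of
either kind. We take for $r$ the canonical retraction of \cite{HW1}, which can be
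described as follows \cite{Shepherd}. Each hyperplane of $X/\G$ defines an
involution of $Y^{(0)}$: cross the edge of $Y$ dual to it if there is one, and
otherwise stay still. Crossing hyperplanes give commuting involutions, and $r(x)$
is obtained from a base vertex of $Y$ by applying the involutions along a path to
$x$. This map sends each cube onto a cube by a projection, which gives the last
assertion and shows that $r^{-1}(N_i\cap Y)$ is locally convex. So $C_i$ is
convex and cocompact, and $C_i\cap Y=N_i\cap Y$.

In (2), each of $C_i\cap C_j$ and $C_i\cap N_j$ is connected and meets $Y$ in
$N_i\cap N_j$. No edge leaves $Y$ from that set, so the three sets coincide.
Finally, (3) holds for a suitable $\G'$ by the theorem on virtually connected
intersections \cite[Theorem 4.25]{HW2}, \cite{Shepherd}: finitely many based local
isometries of compact virtually special complexes have, in some finite cover,
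embedded based elevations with connected intersections.
\end{proof}

\subsection{Fillable pairs}

Call a relatively hyperbolic pair $(G,\cP)$ \emph{fillable} if $G$ is
torsion-free and residually finite, and there are arbitrarily long, peripherally
finite Dehn fillings that are hyperbolic and virtually compact special.

\begin{lemma}\label{Fillable}
The following relatively hyperbolic pairs are fillable.
\begin{enumerate}
\item A free group, with a malnormal family of cyclic subgroups.
\item A mapping torus, with a family consisting of suspensions of a malnormal
family of subgroups $A_i\le F$, and of cyclic groups generated by sections.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is a case of the Malnormal Special Quotient Theorem \cite{Wi1}. In (2),
first kill deep characteristic subgroups of finite index in the $A_i$. By
\cite{Osin}, applied to $F$ and to $G$, the quotient is $\bar F\rtimes\Z$ with
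$\bar F$ hyperbolic, and it is hyperbolic relative to virtually cyclic groups,
hence hyperbolic. It is virtually compact special by \cite{DKM,Agol}. Now apply
the Malnormal Special Quotient Theorem.
\end{proof}

An action of $(G,\cP)$ is \emph{relatively geometric} \cite{EG1} if it is
cocompact, each $P\in\cP$ fixes a point, and each infinite cell stabiliser has
finite index in a conjugate of some $P$.

\begin{proposition}\label{Cubulate}
A fillable pair acts relatively geometrically on a {\rm CAT}$(0)$ cube complex.
\end{proposition}

\begin{proof}
Let $\cX$ be the cusped space. There is a $\delta$ such that $\cX$ and its
quotients $\bar\cX$ by the kernels of all long fillings are $\delta$-hyperbolic.
Balls of any given radius, centred at depth $0$, embed isometrically in $\bar\cX$
if the filling is long enough \cite[\S2]{GMS}. \emph{Uniform} will mean bounded
in terms of $\delta$ alone.

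Fix $L$, large compared with the uniform constants below, and let
$c:[-L,L]\to\cX$ be a geodesic with $c(0)$ at depth $0$. Choose a virtually
special filling that is long compared with $L$, and let $\bar c$ be the image of
$c$. Call a set \emph{central} if its nearest-point projection to $c$ (or
$\bar c$) is uniformly close to the midpoint.

\smallskip
\emph{Step 1: a wall in $\bar\cX$.}
Let $A_\pm$ be the set of vertices with a nearest point $\bar c(s)$ such that
$\pm s\ge C$. Geodesics from $A_-$ to $A_+$ pass close to $\bar c(0)$. If $z$
lies on a geodesic $[z_1,z_2]$ in a horoball, then its depth is at least
$\min_i(\mathrm{depth}(z_i)+d(z,z_i))$, up to a uniform error; and $\bar c(s)$ has
depth at most $|s|$. It follows that, for a suitable uniform $C$, no horoball
meets both $A_+$ and $A_-$. It also follows that a horoball is central if it
meets a central set beyond some uniform depth.

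Let $\G$ be a subgroup of finite index in the filling that acts freely and
cocompactly on a CAT$(0)$ cube complex $X$. After subdividing $X$, choose a
$\G$-map $q:\bar\cX^{(0)}\to X^{(0)}$ that identifies the vertices of positive
depth in each horoball and nothing else. The closures $J_\pm$ of the $q(A_\pm)$ in
$X^*$ are disjoint. Choose a continuous $f:X^*\to[-1,1]$ equal to $\pm1$ on
$J_\pm$, put $J_0=f^{-1}(0)$, and apply the Closing Lemma.

Pull back by $r$ the mod $2$ coboundary of the set $\{f>0\}$, and retain only the
part in $C_0$. This is a cocycle, since any square that contains one of its edges
lies in $C_0$. It defines a partition of $X^{(0)}$ which, by \ref{Closing}(2),
agrees with the original one on $Y\cup N_+\cup N_-$. Pulling back by $q$, we obtain
a partition of $\bar\cX^{(0)}$ that separates $A_+$ from $A_-$. The set $\bar W$
of edges that cross it is central, and is cocompact under the quasiconvex group
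$Q=\Stab_{\G'}(C_0)$.

\smallskip
\emph{Step 2: a wall in $\cX$.}
Take the union of the geodesics between points of $\bar W$, add the horoballs
that it meets beyond the uniform depth above, and let $\bar U$ be a uniform
neighbourhood of the result. If the neighbourhood is large enough then $\bar U$
contains $\bar c[-C-1,C+1]$, and its path metric exceeds the ambient metric by at
most a uniform constant. It is central, and each horoball either lies in it or
meets it to uniformly bounded depth.

Let $U$ be the component of the preimage of $\bar U$ that contains $c(0)$. A ball
of radius $3L$ about a point of $U$ either embeds in $\bar\cX$ or lies in a
horoball inside $U$. So geodesics of $U$ are $L$-local quasigeodesics with
uniform constants, and $U$ is uniformly quasiconvex. It is central, for otherwise
it would pass near a point $c(s)$ far from the midpoint, and so would $\bar U$.

The edges of $U$ that lie over $\bar W$ form a mod $2$ cocycle, because
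$\pi_1\cX$ is generated by conjugates of uniformly short loops. So they define a
wall, and it separates the ends of $c$. Any bi-infinite geodesic extending $c$
has its ends on opposite sides of this wall and outside the limit set of $U$. The
stabiliser of $U$ in the preimage of $Q$ acts cocompactly on $U$ minus the
horoballs that it contains. Hence the translates of $U$ form a locally finite
family, and this stabiliser meets each peripheral subgroup in a finite group or a
subgroup of finite index.

\smallskip
\emph{Step 3: the dual cube complex} (cf.~\cite{BW,EG1}).
There are finitely many orbits of segments $c$. Take a wall for each, with all of
its translates, and form the dual cube complex. The deep part of a horoball is cut
by no wall, so each $P$ fixes a vertex. Pairwise crossing walls have pairwise
intersecting sets $U$, which therefore all meet a ball of uniform radius. If that
ball is deep then they all contain its horoball. So there are finitely many orbits
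of such families, and the action is cocompact.

A geodesic joining the fixed points of a loxodromic element passes through depth
$0$, so its ends are separated by a wall as above, and the element fixes no point.
An infinite cell stabiliser is therefore parabolic, say in $P$. It virtually
preserves the finitely many walls that separate the cell from a $P$-fixed vertex
or cross the cell. By Step 2 so does $P$, and hence the stabiliser has finite
index in $P$.
\end{proof}

\section{Extending from a Peripheral Subgroup}\label{s:extend}

In this section $(G,\cP)$ is fillable and acts relatively geometrically on $X$.
For $P\in\cP$, the cells whose stabilisers have finite index in $P$ form a compact
convex subcomplex $D=D_P$ \cite[Proposition 3.5]{EG2}. A hyperplane \emph{borders}
$D$ if it is dual to an edge with exactly one end in $D$. There are finitely many
$P$-orbits of these. The edges in question have trivial stabilisers, so each
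bordering hyperplane crosses only finitely many others.

A normal subgroup $G'$ of finite index is \emph{deep} if it avoids a sufficiently
large finite subset of $G\smallsetminus1$. For such $G'$, put $P'=P\cap G'$ and let
$K$ be the normal closure of all the $P'$. Then $\bar X=X/K$ is CAT$(0)$ and
contains $D$ as a convex subcomplex \cite[Theorem 1.5]{EG2}. The hyperbolic group
$\G=G'/K$ acts on it freely and cocompactly.

\subsection{The Extension Theorem}

A homomorphism $A\to\Lambda$ is \emph{tame} if it factors as
$A\to R\to\Lambda$, where $R$ is a right-angled Artin group and $A$ maps into
$[R,R]$. Say that $(G,\cP)$ is \emph{two-dimensional} if $G$ acts on a contractible
$2$-complex in which the conjugates of the $P$ are the stabilisers of distinct
vertices, one for each, and all other stabilisers are trivial.

\begin{theorem}[Extension Theorem]\label{Extension}
Let $G'$ be deep, let $h_1,h_2$ border $D_P$, and let $\alpha:P'\to\Lambda$ be a
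homomorphism. Suppose that either
\begin{enumerate}
\item[(a)] $\alpha$ is tame, or
\item[(b)] $(G,\cP)$ is two-dimensional and $\alpha(P')\le[\Lambda,\Lambda]$.
\end{enumerate}
Then $\alpha$ extends to a homomorphism $\psi:G''\to\Lambda$, where $G''\supset K$
has finite index in $G'$. It can be chosen to kill $\Stab_{G''}(h_1)$,
$\Stab_{G''}(h_2)$, and every maximal parabolic subgroup of $G''$ that is not
$G''$-conjugate to $P'$.
\end{theorem}

\begin{proof}
A small punctured neighbourhood of $D$ in $X$ is a principal $P'$-covering of the
corresponding neighbourhood in $\bar X$. Retracting along geodesics towards $D$,
and then radially from $\partial\bar X$ to a large sphere, we extend it to a
covering $\mathcal B$ of $\bar X^*\smallsetminus D$. Let $J_0$ be the closure in
$\bar X^*$ of $\bar h_1\cup\bar h_2$.

\smallskip
\emph{Step 1: $\mathcal B$ has a section over $J_0$.}
If $\bar h_1$ meets $\bar h_2$ then $J_0$ is contractible. Otherwise choose a
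section over the closure of each. At a common limit point $\xi$ these differ by an
element of $P'$, and we must show that it does not depend on $\xi$. Join asymptotic
rays in $\bar h_1$ and $\bar h_2$ by a short geodesic far from $D$. Some hyperplane
$j$ bordering $D$ separates this geodesic from $D$. It crosses both $\bar h_i$, and
since half-spaces are convex the difference at $\xi$ can be measured along $j$.

If $j'$ plays the same role for $\xi'$, then the discrepancy is the holonomy $p$ of
the circuit $\bar h_1,j,\bar h_2,j'$. Bordering hyperplanes that cross do so in a
square with a corner in $D$. So the circuit lifts to a chain of five successively
crossing bordering hyperplanes in $X$, from $h_1$ to $ph_1$. This confines $p$ to
finitely many conjugacy classes, independent of $G'$. As $G'$ is deep, $p=1$.

\smallskip
\emph{Step 2: a map to a Salvetti complex.}
Let $B$ be a large closed ball about a point of $D$, and let $\Omega$ be the
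complement in $\bar X^*$ of the open ball. Classify $\mathcal B$ by a map
$\Omega\to K(P',1)$ that sends $J_0$ to the base point, compatibly with the section.
The Salvetti complex $S$ of a right-angled Artin group is the set of points in a
torus $(\mathbb R/\Z)^m$ whose non-zero coordinates belong to commuting generators.
We claim that $\alpha_*\mathcal B$ is induced, with its section, by a homomorphism
$\pi_1S\to\Lambda$ and a map $\theta:(\Omega,\Omega\cap J_0)\to(S,0)$ whose
coordinates $\theta_i$ are null-homotopic. In case (a) this is immediate.

In case (b), let $Z$ be the contractible $2$-complex. By \cite{Sun}, $K$ is the free
product of its vertex stabilisers, one from each orbit. So $Z/K$ is simply
connected and $H_2(Z/K)=0$. Hence $\G$ has dimension at most $2$, and
$\dim\partial\bar X\le1$ \cite{BM}. We can therefore homotope the classifying map,
relative to $J_0$, so that it sends $\partial\bar X$, and then a neighbourhood of
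$\partial\bar X$, into a finite rose in the $1$-skeleton. Enlarge $B$ so that $\Omega$
lies in this neighbourhood. Write the image under $\alpha$ of each petal as a product
of commutators, and let $S$ be the rose on the letters of these commutators. This
proves the claim.

Compose each $\theta_i$ with a degree-one map of the circle that collapses a
neighbourhood of $0$, and then extend it continuously over $B$. Let $J_i$ be the
closure of $\{\theta_i\ne0\}$. In $\Omega$, the set $J_i$ is disjoint from $J_0$, and
from $J_j$ whenever the $i$th and $j$th generators do not commute.

\smallskip
\emph{Step 3: closing up.}
Apply the Closing Lemma. On $\bar X/\G'$, define $\hat\theta_i$ to be
$\theta_i\circ r$ on the image of $C_i$, and $0$ elsewhere. It is continuous by
\ref{Closing}(1). By \ref{Closing}(2) and (3), $\hat\theta$ agrees with $\theta$ on
$Y$ and takes values in $S$ outside $B$. Moreover it vanishes, outside $B$, on the
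images of $\bar h_1$ and $\bar h_2$, since these lie in the image of $C_0$ and meet
$Y$ only in $\bar h_1\cup\bar h_2$.

Glue the $\Lambda$-covering induced by $\hat\theta$ outside $B$ to
$\alpha_*\mathcal B$ inside. We obtain a principal $\Lambda$-covering of
$(\bar X/\G')\smallsetminus D$ that has a section over the image of each $\bar h_i$.
Let $G''$ be the preimage of $\G'$, and pull this covering back to
$X\smallsetminus G''D$. Near $D$ it is a product, with $P'$ acting on the fibre by
$\alpha$. So it extends to a $G''$-equivariant covering of $X$. Since $X$ is simply
connected, this amounts to a homomorphism $\psi:G''\to\Lambda$ extending $\alpha$.
The stabiliser of $h_i$ preserves a section over $h_i$, and the stabiliser of a point
outside $G''D$ acts trivially on the fibre there. So $\psi$ kills these groups.
\end{proof}

\subsection{Kernels on the cube complex}

\begin{proposition}\label{RelKernel}
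Let $G$, or $G\times\Z$, act on $X$ through $G$. Let $\mathcal V$ be a class of
lattices for this group that is closed under bending. Suppose that each $P$ has a
subgroup $P'$ of finite index such that, for all $h_1,h_2$ bordering $D_P$, some
kernel $k$ from $\mathcal V$ makes $p\mapsto k(h_1,ph_2)$ finite-to-one on $P'$. Then
$X^{(0)}$ carries a proper definite kernel from $\mathcal V$.
\end{proposition}

\begin{proof}
Summing the squares of finitely many of the given kernels and their conjugates, we
obtain a kernel $k$ that is proper on the pairs bordering a common translate of some
$D_P$. The remaining osculating pairs form finitely many orbits, as do the equal and
crossing pairs. Replace $k$ by $\prod_c(k-c)^2$, where $c$ runs over its values on
equal and crossing pairs.

Only finitely many orbits of osculating pairs are now zeros of $k$. They still
osculate in $\bar X$ if the filling is long enough. In a special finite quotient of
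$\bar X$, each of them maps to two distinct hyperplanes that do not cross, while
crossing pairs map to distinct hyperplanes that do. So we can remove these zeros by
adding a function of colours, and the Reflection Lemma applies.

A bound on $\Sigma(v,v')$ bounds the length of a geodesic from $v$ to $v'$. It also
bounds $k$ on the pair of hyperplanes by which the geodesic enters and leaves any
translate of a $D_P$. This leaves finitely many orbits of geodesics.
\end{proof}

If $\alpha:P'\to\GL(W)$ is faithful and $\psi$ is given by the Extension Theorem,
then a kernel of the required kind is obtained by letting $k(gh_1,g'h_2)$ be the sum
of the squares of the entries of $\psi(g^{-1}g')$, for $g,g'\in G''$.

\subsection{Absorbing subgroups}

In this subsection $G$ is any finitely generated group, and $X$ is a $G$-set with
finitely many orbits and abelian stabilisers.

\begin{definition}
A point $x_0\in X$ is \emph{absorbing} if the following holds for every
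$G_1\le G$ of finite index, every right-angled Artin group $R$, and every
homomorphism $\alpha$ from a subgroup of finite index in $G_{x_0}$ to $[R,R]$. There
is a homomorphism $\psi$ from a subgroup of finite index in $G_1$ to $R$ that
virtually agrees with $\alpha$; and for each $x$, either $\psi$ is virtually trivial
on $G_x$, or else $x=gx_0$ with $g\in G_1$ and $a\mapsto\psi(gag^{-1})$ is virtually
conjugate to $\alpha$.
\end{definition}

By Theorem \ref{Extension}(a), $x_0$ is absorbing if $G_{x_0}$ is a peripheral
subgroup of a fillable pair and the other stabilisers lie in other maximal parabolic
subgroups.

Write $\Z^r\oplus\Z^m\oplus\Z^r$ as a sum of \emph{top}, \emph{middle} and
\emph{bottom}, and let $\mathsf H$ be the group of block unitriangular matrices,
which add each summand to those below it. For $A\in\mathrm{Mat}_r(\Z)$, regarded as a
map from top to bottom, $1+A$ is central in $\mathsf H$.

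\begin{lemma}\label{Gadgets}\
\begin{enumerate}
\item Let $x_0$ be absorbing, let $W$ be a tame lattice for $G_{x_0}$, and let
$G_1\le G$ have finite index. There is a genuine $G_1$-lattice that is trivial on
$G_x$ for $x\notin G_1x_0$, and is isomorphic on $G_{x_0}$ to the sum of $W^n$ and a
trivial lattice, for some $n\ge1$.
\item Let $X_0\subset X$ be an invariant set of absorbing points with stabilisers
$\langle y_x\rangle\cong\Z$, the generators being chosen equivariantly. Let
$A_x\in\mathrm{Mat}_r(\Z)$ be constant on orbits. For large $m$, a subgroup of finite
index in $G$ maps to $\mathsf H$ so that, virtually, $y_x^n\mapsto1+nA_x$ and the
other stabilisers are killed.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), compose $\psi$ with $R\to\GL(W)$ and induce to $G_1$.

For (2), fix $x_0\in X_0$. Let $R$ be free of rank two, let $\alpha$ send a power of
$y_{x_0}$ to the commutator of the generators, and map $R$ to the Heisenberg group.
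On the normal core of its domain, $\psi$ has finitely many $G$-conjugates, up to inner
automorphisms. Combine them into a map to a central product of Heisenberg groups. This
map virtually sends $y_x^n$ to the central element $cn$ for all $x\in Gx_0$, where
$c>0$ is independent of $x$, and it virtually kills the other stabilisers.

For each orbit and each matrix entry, take a copy of this map on its own part of the
middle summand, rescaled by a rational number so as to produce that entry of $A_x$.
The copies commute. Their product maps to the rational points of $\mathsf H$, and a
subgroup of finite index maps to the integral points.
\end{proof}

\section{Trees with Unipotent Axes}\label{s:trees}

A \emph{marking} of a mapping torus $G$ is a finite family of subgroups, each of which
is isomorphic to $\Z$ or $\Z^2$ and contains a section. A lattice is
\emph{admissible} if it is unipotent and tame on every conjugate of a marked subgroup.
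Admissible lattices form a class, because a product of right-angled Artin groups is
another. Since $\GL(n,\Z)$ has finite abelianisation, an action that factors through
$\Z$ is always tame (virtually, according to our convention).

\begin{definition}
A mapping torus is \emph{good} if, for every marking $\{A_i\}$, the set
$\coprod G/A_i$ is resolved by admissible lattices.
\end{definition}

A good mapping torus has, for each marking, a faithful genuine admissible lattice. To
see this, add $\langle s\rangle$ to the marking for some section $s$, take a lattice
carrying a definite kernel, add a Jordan block pulled back by $\pi$, and induce.

\subsection{Germs}

Throughout this section a mapping torus $G$ acts cocompactly, acylindrically and
without inversions on a tree $T$. All stabilisers are suspensions, and those of edges
are $\Z$ or $\Z^2$. We are given a finite union $\cZ$ of orbits of axes of sections.
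From now on \emph{axis} means a member of $\cZ$. By acylindricity the stabiliser of an
axis is generated by its section, and there is an $R\ge2$ such that a path of $R$ edges
lies in at most one axis. We mark the stabilisers of edges and of axes.

By Remark \ref{separable}, we can fix a normal subgroup $G_0$ of finite index such that
the axes immerse in $T/G_0$. Let $G_\infty$ be the kernel of $G_0\to\pi_1(T/G_0)$. For
$G_i\le G_0$ normal of finite index in $G$, put
\[
\Theta_i=T/G_i,\qquad\hat\Theta_i=T/(G_i\cap G_\infty).
\]
Then $\hat\Theta_0$ is a locally finite tree in which every axis embeds, and
$\hat\Theta_i\to\hat\Theta_0$ is finite-to-one.

A representation of a graph of groups on a free abelian group $U$ consists of an action
of each vertex group, and for each edge a matrix that intertwines the two actions of the
edge group. A \emph{germ} is a representation of some $\hat\Theta_1$ in which the edge
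groups act unipotently and tamely, and which is \emph{standard} outside a finite
subgraph. This means that the edge matrices there are the identity, and the vertex groups
act by $g\mapsto\tau^{\pi(g)}$ for a fixed rational unipotent matrix $\tau$. Germs can be
pulled back to smaller $G_1$, added, tensored, dualised, conjugated, and bent along
finitely many edges. A \emph{germ kernel} is a kernel on the edges of $T$, for the group
$G_1\cap G_\infty$, that comes from a germ and whose vectors and covectors vanish outside
finitely many orbits.

Both ends of an axis lie in the standard part of a germ. Parallel transport from one end
to the other gives its \emph{transition} $g\in\GL(U)$, defined up to multiplication on
either side by powers of $\tau$. Let $E\subset\End(U)$ be the centraliser of $\tau$. The
axis is \emph{mixing} if $E\cdot g^{-1}Eg\cdot E$ spans $\End(U)\otimes\Q$. When $\tau=1$
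every axis is mixing.

\begin{theorem}\label{TreeThm}
Let $\cG$ be a family of germs, closed under the operations above, with the following
properties.
\begin{enumerate}
\item[(V)] For each vertex $v$, the $G_v$-set of edges at $v$ is resolved by restrictions
of germs in $\cG$.
\item[(T)] For each geodesic $e_0,\dots,e_r$ with $r\ge2$ there is a germ kernel $k$ from
$\cG$ such that, for $t$ in a subgroup of finite index in $G_{e_{r-1}}$, the equality
$k(e_0,te_r)=k(e_0,e_r)$ implies $te_r\in G_{e_0}e_r$.
\item[(M)] Given a germ in $\cG$ and a finite subgraph $D$, one can add another germ so
that every axis either is mixing, or else misses $D$ and has a unipotent transition that
commutes with $\tau$.
\end{enumerate}
Then the set of edges and axes is resolved by admissible lattices, and every axis is an
absorbing point of this set.
\end{theorem}

The proof occupies the rest of the section. We shall use M.~Hall's theorem in the form
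that a finite graph immersed in a finite graph embeds in a finite cover of it.

\subsection{Local information}

Let $D$ be a finite subgraph of $\hat\Theta_1$. Extend the definite kernels provided by
(V) equivariantly, and by zero, and sum finitely many of their squares. We obtain a germ
kernel $k_D$ that vanishes on the diagonal, but on no pair of distinct edges that meet at
a vertex over $D$.

Any finite part of a germ extends, by standard data, to a finite cover of $\Theta_1$, and
so to a lattice for $G$. Summing over conjugates, we obtain a kernel for $G$ that vanishes
on the diagonal but on no pair of adjacent edges. By the Reflection Lemma the vertices, and
hence the edges, carry a definite kernel. Its lattice need not be admissible, but it
entitles us to use Lemma \ref{Isolate} for edges.

\begin{lemma}\label{Windows}
For each $G_1$ there is a $G_2\le G_1$ such that any two directed paths of $R$ edges that
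lie in axes and have the same image in $\Theta_2$ are in the same $G_1$-orbit. Every axis
is absorbing.
\end{lemma}

\begin{proof}
There are finitely many $G_1$-orbits of such paths. Apply Lemma \ref{Isolate}(1) to their
pairs of end edges.

The map $G_2\to\pi_1\Theta_2$ kills the edge groups. The axes map to lines in the
universal cover of $\Theta_2$, whose stabilisers form a malnormal family of cyclic
subgroups. Apply Theorem \ref{Extension}(a) to this pair. By the first assertion, two axes
with the same image line differ by an element of $G_1$, and equal powers of their sections
have the same image in $\pi_1\Theta_2$. This is what the definition requires.
\end{proof}

\begin{lemma}\label{Local}
Let $e_0,\dots,e_r$ be a geodesic and let $n\ge r$. Some germ kernel isolates $(e_0,e_r)$
among the pairs $(e_0,e')$ at distance at most $n$.
\end{lemma}

\begin{proof}
We induct on $r$. Choose $G_1$ so that the geodesic embeds in $\Theta_1$ and $\Theta_1$
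has girth greater than $2n+2$. Colour by $G_1$, and let $D\subset\hat\Theta_1$ be the image
of the $(n+1)$-neighbourhood of $e_0$. If $r\ge2$, let $k$ be given by (T). Take $G_2\le G_1$
small enough that $k$ is invariant under $G_2\cap G_\infty$, and that (T) applies to all
$t\in G_2\cap G_{e_{r-1}}$.

Let $k_1$ be the sum of the squares of the following germ kernels and their transposes.
\begin{enumerate}
\item The kernel equal to $k_D$ on pairs of the same colour, and zero otherwise.
\item If $r\ge1$, a kernel supported on the colours of $(e_{r-1},e_r)$ that vanishes at this
pair. We require, using (V), that all adjacent pairs of these colours at which it vanishes
lie in the $G_2$-orbit of $(e_{r-1},e_r)$.
\item If $r\ge2$, a kernel that does the same for $(e_0,e_{r-1})$, among the pairs
$(e_0,e')$ at distance at most $n$. This exists by induction.
\end{enumerate}
Apply the Reflection Lemma to $k_D^2+Mk_1$ on the subtree over $D$. Let $\Sigma_M(e,e')$ be
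the sum of $\Sigma$ over the four pairs of endpoints. Since $k_1$ vanishes on all the
$(e_i,e_j)$, the number $\Sigma_M(e_0,e_r)$ is independent of $M$. Take $M$ larger than it.

Suppose that $e'$ has the colour of $e_r$, lies within distance $n$ of $e_0$, and satisfies
$\Sigma_M(e_0,e')=\Sigma_M(e_0,e_r)$. Then $k_1$ vanishes on every pair of edges in the
geodesic from $e_0$ to $e'$. By (1), that geodesic immerses in $\Theta_1$, so it has the same
image as $e_0,\dots,e_r$. This settles $r=0$ and, by (2), $r=1$. For $r\ge2$, (2) and (3) give
$e'=gte_r$ with $g\in G_2\cap G_{e_0}$ and $t\in G_2\cap G_{e_{r-1}}$. The further condition
$k(e_0,e')=k(e_0,e_r)$ then forces $e'\in G_{e_0}e_r$.
\end{proof}

\subsection{Correcting the axes}

A kernel on edges is \emph{periodic} if its vectors and covectors are periodic along every
axis. Periodic kernels form a ring that contains the functions of colours.

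\begin{lemma}\label{Correct}
Let $k$ be a germ kernel and let $D\subset\hat\Theta_1$ be finite and connected. On a given
component of the preimage of $D$ in $T$, the kernel $k$ agrees with a periodic kernel from an
admissible lattice for $G$.
\end{lemma}

\begin{proof}
Enlarge $D$ to contain the support of $k$, and add the germ provided by (M). We may assume that
the sum is defined on $\hat\Theta_1$. Take $G_2$ as in Lemma \ref{Windows}. Let
$D_2\subset\hat\Theta_2$ be the preimage of a finite subtree of $\hat\Theta_0$, so large that
$D_2$ is connected and contains the preimage of $D$ and a neighbourhood of the non-standard part.

\smallskip
\emph{The cover.} Consider the covering graph of $\Theta_2$ that consists of $D_2$ with trees
attached. The axes map to lines in it. Each edge lies on finitely many lines, and distinct lines
share segments of bounded length. Call a line \emph{active} if it passes through $D_2$ over $D$.
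On the forward ray of each active line choose four edges, far from $D_2$ and from one another.
Then no other line through a chosen edge meets $D_2$ or a second chosen edge.

Take a finite connected subgraph that contains $D_2$ and the chosen edges, together with the
finitely many lines that meet it. Far out, the rays of these lines are disjoint. Truncate each
line and join its ends to form a cycle immersed in $\Theta_2$, whose length is a multiple of the
translation lengths of the axis stabilisers in $G_2$. Complete the result to a finite cover of
$\Theta_2$.

On this cover, place the sum of $3N$ copies of the germ over $D_2$, and standard data elsewhere.
On the chosen edges, replace the identity by involutions that commute with $\tau$, to be
specified. Consider an axis that does not lie over an active line. A generator of its stabiliser
acts by a power of $\tau$, multiplied by a commuting matrix that is unipotent or an involution. So
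it is virtually unipotent.

\smallskip
\emph{The involutions.} For an axis over an active line, the generator acts by a conjugate of
$zg$. Here $g$ is a transition, acting diagonally on $(U^3)^N$, and $z$ is the product of the four
involutions. By Lemma \ref{Windows}, all axes over this line give the same $g$, up to conjugation
by a power of $\tau$. We shall choose $z$ so that $zg$ has finite order.

For distinct $a,b\in\{1,2,3\}$ and $x\in\End(U)$, write $e_{ab}(x)$ for the block elementary matrix
acting on $U^3$. Let $d$ be the rank of $U$. By the Cayley--Hamilton theorem, the additive span of
the $g^{-i}Eg^i$, over $d^2$ consecutive values of $i$, does not depend on which values are taken.
Call it $\mathcal M$. As the axis is mixing, the triple products from $\mathcal M$ span a group
containing $q\End(U)$ for some $q$. Taking commutators, we see that every elementary matrix of
$\SL(3d,\Z)$ congruent to $1$ modulo $q^2$ is a product of boundedly many $e_{ab}(x)$ with
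$x\in\mathcal M$. By the theorem of Carter, Keller and Paige \cite{Morris}, bounded products of these
elementary matrices include a subgroup $\Delta$ of finite index.

Choose $N$ large, with $g^N\in\Delta$ for every active line. We have
\[
z_Ng\cdots z_2g\,z_1g=g^N\,(g^{-N}z_Ng^N)\cdots(g^{-1}z_1g).
\]
If the $z_i$ range over the groups $e_{ab}(E)$, then any $d^2$ consecutive factors on the right can be
made to equal any $e_{ab}(x)$ with $x\in\mathcal M$. So we can choose the $z_i$ to make the product
trivial. Let $z$ be the cyclic shift of the $N$ summands $U^3$, followed by
$z_1\oplus\dots\oplus z_N$. Then $(zg)^N=1$. The shift is a product of two involutions commuting with
$\tau$. So is $\bigoplus z_i$, because changing the sign of one copy of $U$ conjugates $e_{ab}(x)$ to
its inverse.

The resulting lattice is admissible. Extend $k$ to it by zero. On an axis over an active line the
vectors are periodic, because $zg$ has finite order. On every other axis they vanish.
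\end{proof}

Combining Lemmas \ref{Local}, \ref{Correct} and \ref{Isolate}, we have:

\begin{lemma}\label{Bounded}
Among the pairs of edges at distance at most $n$, every finite union of $G$-orbits is the zero set of
a periodic kernel from an admissible lattice. \qed
\end{lemma}

\subsection{Affine bending}

If there are no axes then Lemma \ref{Bounded} and the Reflection Lemma complete the proof, so suppose
that there are some. Let $k$ be a periodic admissible kernel whose zeros, among the pairs at distance
at most $R$, are the diagonal and the pairs that lie in a common axis.

By Hall's theorem there is a finite simplicial quotient graph $\Theta$ of $T$, by a group for which $k$
is equivariant, with the following properties. Each axis maps to an embedded cycle, whose length
$l>2R$ is a multiple of the period of $k$; and edges of this cycle that are within distance $R$ in
$\Theta$ are within distance $R$ along the cycle. Colour by $\Theta$, and set $k$ to zero on pairs whose
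colours are more than $R$ apart. Now $k$ vanishes on \emph{every} pair of edges in a common axis.

Let $\ell$ be the largest of the lengths $l$. Perform the construction of Subsection \ref{ss:bend} with
$N=100\ell^2$, taking $b=1$ on adjacent colours and $b=0$ on other pairs of distinct colours.

The bent lattice is admissible. Its restrictions to edge groups are unchanged by the bending. Let $y$
translate an axis through a multiple of $l$, and put the base vertex on the axis. Then $\rho'(y)$
preserves the span of the $l$ vectors $\alpha_e$ on the axis, and agrees with $\rho(y)$ on the quotient.
On the span it is a power of a Coxeter element of type $\tilde A_{l-1}$, whose eigenvalues are roots of
unity.

For a geodesic $e_1,e_2,\dots$, let $c_n$ be as in \eqref{recursion} and put $S_n=c_1+\dots+c_n$, with
$S_n=0$ for $n\le0$. Call $n$ a \emph{break} if $n\le R$, or if $e_{n-R},\dots,e_n$ does not lie in an
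axis.

\begin{lemma}\label{Growth}
We have $c_n>0$, and $c_n\ge c_i/4$ for all $i<n$. If $n$ is a break then $c_n\ge S_{n-R}$. Otherwise,
if $e_a,\dots,e_n$ is the longest terminal segment lying in an axis, then
\[
c_n\ge(n-a+1)(1+16\ell S_{a-1})/4\ell .
\]
\end{lemma}

\begin{proof}
Let $W_n$ be the sum of the $c_i$ with $i\le n$ and $\alpha_{e_i}=\alpha_{e_n}$. We add the inequality
$W_n\ge S_n/5\ell$ to the statement, and induct on $n$. Since every $\beta_e(\alpha_f)$ is at least $-2$,
the inductive hypothesis gives, for $m<n$,
\begin{equation}\label{big}
k(e,e_m)\ne0\quad\Longrightarrow\quad
\sum_{i\le m}\beta_e(\alpha_{e_i})c_i\ \ge\ NW_m-2S_m\ \ge\ 16\ell S_m .
\end{equation}

Suppose that $n$ is a break. For $n-R<i<n$ we have $\beta_{e_n}(\alpha_{e_i})\ge0$, because edges of the
same colour that are this close do not lie in a common axis. For $i=n-1$ this coefficient is at least $1$.
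Together with \eqref{big} for $m=n-R$, this gives $c_n\ge1+c_{n-1}+S_{n-R}$. Hence $c_n\ge c_i/4$ for
$i<n$, and $S_n\le(4R+1)c_n\le5\ell W_n$.

Now suppose that $n$ is not a break. Put $S=S_{a-1}$, and for $a\le j\le n$ let
$I_j=1+\sum_{i<a}\beta_{e_j}(\alpha_{e_i})c_i$. Along the axis, the coefficients in \eqref{recursion}
depend only on $j-i$, and have generating function $(x+x^{l-1}-2x^l)/(1-x^l)$. Therefore
\begin{equation}\label{green}
c_i=\sum_{j=a}^i\gamma_{i-j}I_j,\qquad\text{where}\quad
\sum_m\gamma_mx^m=\frac{1+x+\dots+x^{l-1}}{1-x^{l-1}} .
\end{equation}
Each $\gamma_m$ is $1$ or $2$. The sequence $I_j$ has period $l$, and $I_j\ge-2S$. The edges $e_{a-1}$ and
$e_{a+R-1}$ do not lie in a common axis, by the choice of $a$ and $R$. So $I_{a+R-1}\ge1+16\ell S$, by
\eqref{big}; this is trivial if $a=1$.

Let $J$ be the sum of the positive $I_j$. Then $J\ge(n-a+1)(1+16\ell S)/2\ell$, and the negative $I_j$ sum to
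at least $-J/4$. By \eqref{green}, $c_n\ge J/2\ge S$, and $c_i\le2J$ for $a\le i\le n$. This proves the
stated inequalities. Finally,
$S_n\le S+4l\,(c_n+c_{n-l}+c_{n-2l}+\cdots)\le5\ell W_n$, where the sum is over indices at least $a$.
\end{proof}

\subsection{The proof of Theorem \ref{TreeThm}}

By Lemma \ref{Growth}, $\Sigma(v,v')\ge d(v,v')$. So the edges carry a definite admissible kernel, and by
Lemma \ref{Bounded} each pair of edges can be isolated.

For an axis $Z$, choose a vertex $v\in Z$ and a positive power $y$ of its section that translates through a
multiple of $l(l-1)$. Apply \eqref{green} with all $I_j=1$. It shows that $\omega_{y^mv}$, and likewise
$\lambda_{y^mv}$, is a quadratic polynomial in $m$. Their leading coefficients are fixed by $\rho'(y)$. Make
these choices equivariantly for a subgroup of finite index, and clear denominators. Then the coefficient of
$m^2m'^2$ in $\Sigma(y^mv,y'^{m'}v')$ defines an admissible kernel $\Sigma(Z,Z')$. It vanishes when $Z=Z'$,
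since $\Sigma$ grows quadratically along an axis.

Let $Z\ne Z'$. For large $m$ and $m'$, the geodesic from $y^mv$ to $y'^{m'}v'$ runs along $Z$, crosses to $Z'$,
and runs along $Z'$. By Lemma \ref{Growth}, the sum $S_n$ is at least a constant times $m^2$ shortly before the
geodesic leaves $Z$. The first edge after it leaves is a break, so all subsequent $c_n$ are at least a constant
times $m^2$. The final run multiplies the sum by at least a constant times $m'^2$. Thus
\[
\Sigma(Z,Z')\ge\kappa\,(1+d(Z,Z'))
\]
for a constant $\kappa>0$. In particular the axes carry a definite kernel.

It remains to isolate $(Z,Z')$. A pair $(Z_1,Z_1')$ with the same value of $\Sigma$ satisfies
$d(Z_1,Z_1')\le n$ for a fixed $n$. Choose $G_1$ so that $Z$ and $Z'$ map to distinct lines $L,L'$ in the
universal cover of $\Theta_1$. Let $I\subset L$ and $I'\subset L'$ be non-empty finite segments containing all
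the points within distance $n$ of the other line. Choose edges $e\in Z$ and $e'\in Z'$ whose images lie $R$
edges beyond $I$ and $I'$. Let $k'$ be a periodic admissible kernel that cuts out the orbit of $(e,e')$ among
pairs at distance at most $n'=n+|I|+|I'|+2R+2$.

By Hall's theorem there is a finite cover of $\Theta_1$ in which $L$ and $L'$ map to long embedded cycles, whose
lengths are multiples of the period of $k'$, and which come within distance $n$ of each other only along $I$ and
$I'$. Let $G'$ be a subgroup of finite index in the corresponding group, for which $k'$ is equivariant. By
periodicity, the rule $(gZ,g'Z')\mapsto k'(ge,g'e')$, for $g,g'\in G'$, defines a kernel on axes.

Suppose that this kernel vanishes at $(Z_1,Z_1')=(gZ,g'Z')$, and that $d(Z_1,Z_1')\le n$. The closest points of
these axes lie over $I$ and $I'$. Let $e_1\in Z_1$ and $e'_1\in Z_1'$ be the nearby edges with the same images as
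$e$ and $e'$. They are at distance at most $n'$, and $k'(e_1,e_1')=0$ by periodicity. So $(e_1,e_1')=h(e,e')$ for
some $h\in G$. The geodesic from $e_1$ to $e_1'$ begins with $R$ edges that lie in both $Z_1$ and $hZ$, so
$Z_1=hZ$. Similarly $Z_1'=hZ'$. Thus $(Z,Z')$ is isolated.

The same argument, with $Z'$ replaced by a single edge and using the coefficient of $m^2$, isolates a pair
consisting of an axis and an edge. Lemmas \ref{Isolate} and \ref{Windows} complete the proof. \qed

\medskip
We shall use Theorem \ref{TreeThm} to prove that groups are good, as follows. Given a marking, put the axes of
the marked subgroups that are not elliptic into $\cZ$; these subgroups are cyclic, by acylindricity. If a marked
subgroup $A$ fixes a vertex and is not already an edge stabiliser, attach at such a vertex an orbit of
\emph{leaves}. These are edges with stabiliser $A$ whose other end has valence one.

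\section{Linear Growth}\label{s:linear}

Let $\phi$ be unipotent on homology and of at most linear growth. If $F$ is not abelian, then $G$ acts on a
bipartite tree of the following kind \cite{AM}; see also \cite{AHK}. A \emph{white} vertex $u$ has stabiliser
$F_u\times\langle t_u\rangle$, where $F_u\le F$ is non-abelian of finite rank and $t_u$ is a section. A
\emph{black} vertex has as stabiliser a maximal $\Z^2$, which fixes all the incident edges. The stabilisers of
distinct edges at $u$ intersect in $\langle t_u\rangle$, and distinct white neighbours of a black vertex have
distinct $t_u$. This action is acylindrical. If $F\cong\Z$ we take a single black vertex. The group $G=\Z$ is
clearly good.

Given a marking, we add black vertices of valence one where necessary, so that each elliptic marked subgroup fixes
a black vertex. We attach all the leaves to black vertices. The \emph{special} sections of a black vertex are the
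$t_u$ of its white neighbours and the sections generating its cyclic leaves. There are finitely many.

\begin{proposition}\label{Linear}
The family of all germs on this tree satisfies {\rm(V), (T)} and {\rm(M)}. Hence $G$ is good.
\end{proposition}

\subsection{Pencils}

We work with subgroups $G_1$ such that $\pi(G_1)=p\Z$ and $s^p\in G_1$ for every section $s$. There are arbitrarily
small ones. Let $C\in\mathrm{Mat}_r(\Z)$ be the companion matrix of $\prod_{|\mu|\le L}(x-\mu)$, where $L$ is large.
Each eigenvalue $\mu$ is simple, and $\mu-C$ has cokernel $\Z$. So the matrices $\mu-C$ are all equivalent under
$\GL(r,\Z)\times\GL(r,\Z)$.

Let $b$ be a black vertex of $\hat\Theta_1$, with group $A$, and let $a$ generate $A\cap F$. A \emph{pencil} at $b$ is
a homomorphism $N:A\to\mathrm{Mat}_r(\Z)$ such that
\[
N(a)=cI\quad(c\ne0),\qquad N(s^p)=\mu_s-C\quad\text{for each special }s,
\]
where the $\mu_s$ are eigenvalues of $C$. One may prescribe $c$, and prescribe $\mu_s=0$ for one $s$, provided that $L$
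is large enough. The $\mu_s$ are distinct. At a \emph{plain} vertex we put $N(a)=0$ and $N(s^p)=-C$ instead. In both cases
$A$ acts on $U=\Z^r\oplus\Z^m\oplus\Z^r$ by $1+N\in\mathsf H$. This action is tame if $m\ge2r$, since two generators of $A$
can be written as commutators in commuting subgroups of $\mathsf H$, which use disjoint parts of the middle summand.

\emph{Any choice of pencils at finitely many black vertices, the rest being plain, extends to a germ.} To construct it, let
each $t_u^p$ act by $1-C$. On an edge from a pencil to $u$, choose a block diagonal matrix, trivial on the middle summand,
that carries $N(t_u^p)$ to $-C$. On all other edges take the identity. This prescribes central elements of $\mathsf H$ for
the cyclic subgroups of $F_u$ that fix edges. These form a malnormal family, so Lemma \ref{Gadgets}(2) provides the action
of $F_u$, after passing to a smaller $G_1$. If all the prescribed elements are trivial, we let $F_u$ act trivially.

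For a special section $s$ of a pencil, let $v_s$ be a non-zero top vector killed by $N(s^p)$, and let $w_s$ be a non-zero
bottom covector that kills its image. Both are fixed by $s^p$. Since $\mu_s$ is a simple eigenvalue,
\begin{equation}\label{jump}
t\mapsto\langle w_s,tv_s\rangle\quad\text{is a non-zero homomorphism on }A/\langle s^p\rangle .
\end{equation}

\subsection{The proof of Proposition \ref{Linear}}\

\smallskip
\emph{Property} (V). At a black vertex, the only pairs of orbits of edges that give infinitely many orbits of pairs consist
of cyclic leaves with the same $s$. For these, \eqref{jump} provides a proper kernel. Adding functions of colours resolves
the edges at this vertex.

At a white vertex $u$, apply Section \ref{s:extend} to $F_u$ and its family of cyclic edge groups. Let $\alpha$ send a
generator of $P'$ to the commutator of two free generators, and let $\psi$ be given by the Extension Theorem. Map the free
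group to $\mathsf H$ so that this commutator goes to $1+I$. Choose $G_1$ so that $\psi$ is defined on $G_1\cap F_u$, and let
$t_u^p$ act by $1-C$. Then each adjacent black group acts by a pencil or is plain, so this action extends to a germ. The
stabilisers of $h_1$ and $h_2$ act through powers of $t_u^p$, so they fix $w_{t_u}$ and $v_{t_u}$. By \eqref{jump}, the
hypothesis of Proposition \ref{RelKernel} holds for the class of restrictions of germs. This class is closed under bending,
since bending changes the action of each edge group only by conjugation. Proposition \ref{RelKernel} and Lemma \ref{Isolate}
now resolve the edges at $u$.

\smallskip
\emph{Property} (T). The edge $e_{r-1}$ is not a leaf, so its stabiliser $A$ is that of its black end $b$. If
$(A\cap G_{e_0})(A\cap G_{e_r})$ has finite index in $A$ there is nothing to prove. So we may assume that
$A\cap G_{e_r}=\langle s\rangle$ with $s$ special, and that $A\cap G_{e_0}\le\langle s\rangle$.

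Put a pencil at $b$. Then $G_{e_r}$ acts through $s$, so it fixes $v_s$, and $A/\langle s\rangle$ moves $v_s$ by multiples of
the non-zero bottom vector $v'=N(a)v_s$. We need a covector that is fixed by $G_{e_0}$ and is non-zero on $v'$. If all the
other vertices are plain, then $G_{e_0}$ acts through a special section of $b$. If that section is $s$, take $w_s$.

Otherwise it is $t_u\ne s$, where $u$ is the white vertex preceding $b$, and no power of $t_u$ fixes $e_0$. So the path
continues backwards from $u$ to a black vertex $b'$, and then to a leaf or through a white vertex, whose section $s'$ is not
$t_u$. Put a pencil at $b'$ as well. Then $G_{e_0}$ acts through $s'$ and fixes $w_{s'}$. Transport everything to $u$. As
$s\ne t_u$, the vector $v'$ lies in the rational image of $C$. As $s'\ne t_u$, the covector $w_{s'}$ is non-zero on that image.
We are free to change the matrix on the edge from $b$ to $u$ by the stabiliser of $C$, which induces every automorphism of the
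image of $C$. So we can arrange that $\langle w_{s'},v'\rangle\ne0$.

\smallskip
\emph{Property} (M). Enlarge $D$ so that it contains the non-standard part of the given germ, and the black neighbours of each
of its white vertices. For each black $b\in D$, let $V_b$ be a germ with a single pencil, at $b$. Add
$\bigoplus_bV_b^{\otimes n}$, where $n+1$ is at least the size of every Jordan block of the given $\tau$. An axis that misses
$D$ has transition in $\mathsf H$ for each $V_b$, and $\tau$ is central there. So its transition in the sum is unipotent and
commutes with $\tau$.

An axis that meets $D$ passes through some $b\in D$, between two white vertices with distinct sections. Since $C$ is
diagonalisable over $\Q$, the space $V_b\otimes\Q$ has a two-dimensional summand on which $\tau$ is a Jordan block and
$g^{-1}\tau g$ is trivial. So $V_b^{\otimes n}\otimes\Q$ has a summand $J$ on which $\tau$ is a Jordan block of size $n+1$ and
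$g^{-1}\tau g$ is trivial. Thus $g^{-1}Eg$ spans a space that contains $\End(J)$. Every Jordan block of $\tau$ is both a
submodule and a quotient of $J$, so $E\cdot\End(J)\cdot E$ spans all endomorphisms. The axis is therefore mixing. \qed

\section{Absorbing Splittings}\label{s:absorb}

Let a mapping torus $G$ act on a tree as in Section \ref{s:trees}, except that we do not assume acylindricity. Suppose that the
edges are oriented, invariantly, from a \emph{source} to a \emph{sink}, and that each edge is an absorbing point of the
$G_v$-set of edges at its sink $v$. We then call the splitting \emph{absorbing}. A leaf is trivially absorbing at its free end,
which we take to be its sink.

A lattice $V$ for $G_v$ is \emph{emissible} if it is admissible for the incident edge groups and the following holds for each
edge $e$ with sink $v$. Let $w$ be the source of $e$. There is a genuine admissible $G_w$-lattice $V_e$, trivial on every edge
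with sink $w$, whose restriction to $G_e$ is isomorphic to $V|_{G_e}\oplus W_e$ with $W_e$ tame. Emissible lattices form a class.

\begin{lemma}\label{Emit}
If all edges other than leaves have cyclic stabilisers, and $v$ is not the free end of a leaf, then every admissible lattice for
$G_v$ is emissible.
\end{lemma}

\begin{proof}
Apply Lemma \ref{Gadgets}(2) to $G_w$, with $r=1$ and $A_x=-1$ for the sections $y_x$ that generate the edge groups with sink $w$.
Let $z$ generate the centre of $\mathsf H$, and multiply the resulting homomorphism by $z^\pi$. Now the edges with sink $w$ are
virtually killed, and all the other edge groups act by $z^\pi$.

In the symmetric powers of the standard representation of $\mathsf H$, the element $z$ has Jordan blocks of every size. So a sum of
these powers contains $V|_{G_e}\otimes\Q$ as a $z$-summand. Choose a lattice in this sum of the form $V|_{G_e}\oplus W$. It is
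preserved by a subgroup of finite index in $\mathsf H$. Pull it back and induce to $G_w$. Every edge group acts through $\pi$, so
the tameness conditions hold.
\end{proof}

\begin{proposition}\label{Absorb}
Suppose that the splitting is absorbing, and that the edges at each vertex are resolved by emissible lattices. Then the action is
acylindrical, and the germs with $\tau=1$ satisfy {\rm(V), (T)} and {\rm(M)}.
\end{proposition}

\begin{proof}
Take $\alpha$ injective, and $G_1$ arbitrarily small, in the definition of absorbing. We see that an edge group meets the other edge
groups at its sink trivially. So paths of three edges have trivial stabiliser. Property (M) is automatic.

Choose $G_1$ so that $\hat\Theta_1$ has large girth. Let $V$ be an emissible lattice at a vertex $v$ of $\hat\Theta_1$. After adding
conjugates, we may assume that it is genuine. For each edge $e$ with sink $v$, place $V_e$ at the source of $e$, and use Lemma
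\ref{Gadgets}(1) to add at $v$ a lattice that supplies $W_e$ on $e$ and is trivial on the other edges. The edges that remain unmatched
all lead away from these vertices, to distinct sinks. At each such sink, use Lemma \ref{Gadgets}(1) to match the incoming edge while
leaving all the others trivial.

Lemma \ref{Gadgets}(1) supplies only multiples of the required lattices, so we replace the lattices by suitable multiples, and add
trivial summands to equalise the ranks. The two actions of each edge group are then virtually isomorphic. As the vertex lattices are
genuine, they can be glued over the preimage of this finite tree in some $\hat\Theta_2$. Extending trivially, we obtain a germ
\emph{based at $v$}, whose restriction to $G_v$ has $V$ as a summand. This proves (V). Note that this germ is trivial on an edge $f$
whenever the path from $v$ to $f$ traverses some earlier edge from source to sink.

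For (T), choose $G_1$ so that $e_0,\dots,e_r$ embeds in $\hat\Theta_1$ with a large tree-like neighbourhood. Let $v$ be the common vertex
of $e_{r-1}$ and $e_r$. Suppose first that $v$ is the source of $e_{r-1}$. A germ based at $v$ is trivial on $G_{e_0}$. If it carries a
definite kernel on the edges at $v$, then it has a vector $u$, fixed by $G_{e_r}$, such that $tu=u$ only if $te_r=e_r$. Every covector is
fixed by $G_{e_0}$. So the sum of the squares of the coordinates of $tu-u$ is the value at $(e_0,te_r)$ of a germ kernel, as required.

Suppose now that $v$ is the sink of $e_{r-1}$. The germs based at vertices over the image $D$ of $e_0,\dots,e_{r-2}$ are trivial on
$G_{e_r}$. Form $k_D$ from these germs, and apply the Reflection Lemma to the subtree over $D$. The bent germ is still trivial on
$G_{e_r}$. It has a vector $u$, fixed by $G_{e_0}$, such that $tu=u$ only if $te_0=e_0$. Conclude as before, with the roles of $e_0$ and
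$e_r$ exchanged.
\end{proof}

\section{Assembling the Mapping Torus}\label{s:end}

Embeddability in some $\SL(n,\Z)$ passes to finite extensions, so we are free to replace $\phi$ by a power. Only finitely many subgroups,
splittings and train track maps will be used, up to conjugacy, and we choose at the outset a power that is adapted to all of them.

\subsection{Polynomial growth}

\begin{proposition}\label{Polynomial}
If $\phi$ grows polynomially, then the mapping torus of a suitable power of $\phi$ is good.
\end{proposition}

\begin{proof}
Represent the power by a completely split train track map $f$ \cite{FH}. All vertices are fixed, and each edge is fixed or satisfies
$f(E)=E\cdot u$, with $u$ a loop in lower strata. Say that $E$ has \emph{degree} $d$ if $|f^n_\#(E)|$ grows like $n^d$. If $E$ has degree
$1$, then $u$ crosses only edges of degree at most $1$. If $E$ has degree $d\ge2$, then $u$ crosses only edges of degree less than $d$. This
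is because the terms in the complete splitting of $u$ are edges of smaller degree, Nielsen paths and exceptional paths, and the last two cross
only edges of degree at most $1$ (cf.~\cite{Macura,AHK}). We prove the proposition for all graph maps with these properties, by induction on
the largest degree $d$. Proposition \ref{Linear} covers $d\le1$.

Let $d\ge2$. Cutting the edges of degree $d$ splits $G$ over cyclic groups. The vertex groups are the mapping tori of the remaining components.
Each vertex $v$ of the graph determines a conjugacy class of \emph{vertex sections} $t_v$. An edge $E$ from $v$ to $w$ identifies $t_v$ with a
section $y_E$ of the vertex group $B$ at $w$. We take $B$ to be the sink.

If $y_E$ and $y_{E'}$ are conjugate in $B$, with $E\ne E'$, then there is a Nielsen path $E'\gamma\bar E$ with $\gamma$ in the lower subgraph.
Replace $E'$ by a fixed edge homotopic to this path. This retains the stated properties and reduces the number of edges of degree $d$. So we may
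assume that the $y_E$ are pairwise non-conjugate in their vertex groups.

For sections $s,s'$ of $B$, write $s\sim s'$ if the length of $s^ns'^{-n}$ in the free fibre is $O(n^{d-1})$. This is an equivalence relation. All
the vertex sections of $B$ are equivalent, and $y_E\not\sim t_w$ because $E$ has degree $d$. We claim that every section $s$ that is elliptic in
the tree used for $B$ is equivalent to $t_w$. If $d\ge3$, then $s$ lies in a conjugate of the mapping torus of a graph map of degree at most $d-2$,
and the claim is clear. If $d=2$ and $B$ is not abelian, then $s$ lies in some $F_u\times\langle t_u\rangle$, so $s\sim t_u$. Conjugation by
$t_w^nt_u^{-n}$ carries two non-commuting elements of $F_u$ to elements of length $O(n)$, so $t_u\sim t_w$. The case of abelian $B$ is trivial.

It follows that the $y_E$ have axes in the tree of $B$. These lie in distinct orbits, and none of them is the axis of a vertex section. A marked
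subgroup of $G$ that stabilises one of them is an edge stabiliser, so it receives no leaf. By Theorem \ref{TreeThm} for $B$, the splitting of $G$,
with its leaves, is absorbing. The vertex groups are good by induction. Now apply Lemma \ref{Emit}, Proposition \ref{Absorb} and Theorem
\ref{TreeThm}.
\end{proof}

\subsection{Surfaces}

Now let $\phi$ be arbitrary. The maximal polynomially growing subgroups of $F$ form a finite malnormal family $\mathcal A$ of finitely generated
subgroups \cite{Levitt}, and $G$ is hyperbolic relative to the family $\cP$ of their suspensions \cite{DL,Ghosh}. One may add to $\cP$ finitely many
non-conjugate groups generated by non-parabolic sections, since these are maximal elementary subgroups. The resulting pairs are fillable by Lemma
\ref{Fillable}. The same remarks apply to every suspension in $G$.

\begin{lemma}\label{JSJ}
Let $\mathcal C$ be a finite, invariant, malnormal family of finitely generated subgroups of $F$ that carries every member of $\mathcal A$. Let $F'$ be
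a factor of the Grushko decomposition of $F$ relative to $\mathcal C$ that contains a member of $\mathcal C$. Then $F'$ has a bipartite splitting,
invariant under a power of $\phi$. The vertex groups of one type are members of $\mathcal C$. Those of the other type are surface groups not carried by
$\mathcal C$, whose incident edge groups are their boundary subgroups.
\end{lemma}

\begin{proof}
The group $F'$ is hyperbolic and one-ended relative to the conjugates of members of $\mathcal C$ that it contains. Consider its canonical JSJ tree
\cite[\S3.3]{GL}. A power of $\phi$ acts by conjugation on each rigid vertex group and on each cyclic one \cite[Proposition 4.1]{GL}. Such a group grows
polynomially, so it is carried by $\mathcal C$. Hence only parabolic and surface vertices occur. A boundary subgroup that is not an edge group is a member
of $\mathcal C$, and we add a vertex for it.
\end{proof}

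Let $F_1,\dots,F_m$ be the factors obtained in this way from $\mathcal C=\mathcal A$.

\begin{proposition}\label{Surfaces}
The suspension of each $F_i$ is good.
\end{proposition}

\begin{proof}
It acts on the tree of Lemma \ref{JSJ}. Its vertex groups are members $P$ of $\cP$, which are good by Proposition \ref{Polynomial}, and suspensions $M$ of
surface groups. Each $M$ is hyperbolic relative to its incident edge groups, which are isomorphic to $\Z^2$. We make $M$ the sink of these edges. Given a
marking, attach each leaf at a vertex $P$ if possible. The leaves that remain at $M$ are generated by non-parabolic sections, and we add them to the
peripheral structure of $M$. By Theorem \ref{Extension}(a), the splitting is absorbing.

No edge has sink $P$, so the edges at $P$ are resolved by emissible lattices. For an edge from $P$ to $M$, let $W$ be the restriction of a faithful genuine
admissible $P$-lattice. For a leaf at $M$, let $W$ be a Jordan block. In each case $W$ is tame and faithful. The lattices for $M$ that the Extension Theorem
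produces from $W$ restrict, on each edge group, to a conjugate of $W$ or to a trivial lattice. So they are emissible. Emissibility is preserved by bending.
By Proposition \ref{RelKernel} and Lemma \ref{Isolate}, the edges at $M$ are resolved by emissible lattices. Apply Proposition \ref{Absorb} and Theorem
\ref{TreeThm}.
\end{proof}

\subsection{Relatively polynomial growth}

We now measure the growth of conjugacy classes in the Bass--Serre tree of a free splitting of $F$ whose non-trivial vertex groups are the $F_i$. Dahmani and
Krishna \cite{DK} show that the maximal subgroups of polynomial growth in this sense form a finite malnormal family $\mathcal C$ of finitely generated subgroups.
They show also that no element of $G\smallsetminus F$ normalises two distinct conjugates of members of $\mathcal C$. So the family $\mathcal Q$ of their
suspensions is malnormal in $G$.

\begin{lemma}\label{TwoDim}
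The family $\mathcal C$ is a free factor system. The pair $(G,\mathcal Q)$ is fillable and two-dimensional.
\end{lemma}

\begin{proof}
Apply Lemma \ref{JSJ} to $\mathcal C$. The boundary subgroups of a surface vertex would be periodic, and hence carried by $\mathcal A$. A surface group is freely
indecomposable relative to its boundary, so it would be carried by some $F_i$, and hence by $\mathcal C$. Thus there are no surface vertices, and each relative
Grushko factor is a member of $\mathcal C$.

A suspension is undistorted in $G$, since nearest-point projection in each coset of $F$ is a coarsely Lipschitz retraction onto it. So the members of $\mathcal Q$
are relatively quasiconvex in $(G,\cP)$ \cite{Hruska}. A malnormal family of relatively quasiconvex subgroups that carries $\cP$ is again a peripheral structure
\cite[Theorem 1.1]{Yang}. It is fillable by Lemma \ref{Fillable}.

Finally, represent $\phi$ on a graph in which $\mathcal C$ is realised by an invariant subgraph. In the universal cover of the mapping torus, collapse to a point each
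component lying over the mapping torus of that subgraph. This gives the required contractible $2$-complex.
\end{proof}

\begin{proposition}\label{RelPoly}
Each member of $\mathcal Q$ is good.
\end{proposition}

\begin{proof}
We show, by induction on rank, that the suspension of $F'$ is good whenever $F'$ has relatively polynomial growth and belongs to an invariant free factor system that
carries the $F_i$. If $F'$ is one of the $F_i$, this is Proposition \ref{Surfaces}.

Otherwise, take a relative train track map for $F'$ that realises the $F_i$ which it contains \cite{BFH}. The top stratum cannot be exponential. So a power of $\phi$
preserves a one-edge free splitting of $F'$ in which these $F_i$ are elliptic. The vertex groups are non-trivial, since an invariant cyclic factor would be one of the
$F_i$. The suspension of $F'$ therefore splits over a group $\langle s\rangle$ generated by a section, and its vertex groups are good by induction.

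The section $s$ cannot be parabolic in the vertex groups at both ends of its edge, for it would then lie in two distinct conjugates of members of $\cP$. Take as the sink
an end $v$ at which it is not parabolic. No other edge at $v$ has stabiliser $\langle s\rangle$. Indeed $\langle s\rangle$ is malnormal in $G_v$, so such an edge would be
the image of ours under a hyperbolic element of $F'$ that commutes with $s$. That element would have a periodic conjugacy class not carried by the $F_i$.

Given a marking, add $\langle s\rangle$ and the groups of the non-parabolic leaves at $v$ to the peripheral structure of $G_v$. By Theorem \ref{Extension}(a) the splitting
is absorbing. Apply Lemma \ref{Emit}, Proposition \ref{Absorb} and Theorem \ref{TreeThm}.
\end{proof}

\subsection{The proof of Theorem \ref{Main}}

By Proposition \ref{RelPoly}, each $Q\in\mathcal Q$ embeds in a group $\SL(n,\Z)$ with $n\ge3$, and this group is perfect. If $\mathcal Q=\{G\}$ we are done. Otherwise, by
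Lemma \ref{TwoDim} and Proposition \ref{Cubulate}, $(G,\mathcal Q)$ acts relatively geometrically on a CAT$(0)$ cube complex $X$, and Theorem \ref{Extension}(b) applies to
these embeddings. So the class of all lattices satisfies the hypothesis of Proposition \ref{RelKernel}, and $X^{(0)}$ carries a definite kernel from some lattice $V$.

An element that acts trivially on $V$ fixes every vertex of $X$. It is trivial, because $G$ is torsion-free and $\mathcal Q$ is a malnormal family of proper subgroups. Thus a
subgroup of finite index in $G$ embeds in $\GL(V)$. Inducing, and adding a one-dimensional summand to correct the determinant, we embed $F\rtimes_\phi\Z$ in $\SL(n,\Z)$ for
some $n$. \qed

\end{document}
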